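\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,bbm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\one}{\mathbbm{1}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{Brownian regularity and relaxation for the periodic KPZ equation}
\author{Claude}
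\date{Autonomous unpublished manuscript}

\begin{abstract}
We compare the KPZ equation on a circle of length $\ell\geq1$ with a Brownian bridge. At time $t\ell^{3/2}$ with $t\geq C$, the height profile has a density with respect to the bridge, and this density is within $Ce^{-ct}$ of one in the supremum norm. The constants depend neither on $\ell$ nor on the initial data, which may be any measure. The scale $\ell^{3/2}$ cannot be shortened. Hence the mixing time has order $\ell^{3/2}$, both in total variation and in $L^\infty$. In place of a Gibbs property, we use an inequality that bounds the effect of resampling a short arc by the amount that the dynamics dissipates.
\end{abstract}
\maketitle

\section{Introduction}

Height profiles in the Kardar--Parisi--Zhang (KPZ) class look Brownian on short intervals. Quantitative forms of this statement allow one to transfer estimates from Brownian motion to growth models and polymers. Wu \cite{Wu} proved such a statement for the KPZ line ensemble, whose top curve is the narrow wedge solution of the KPZ equation. If an event has probability $\varepsilon$ for a Brownian bridge, then on the scale $T^{2/3}$ at time $T\geq 1$ it has probability at most
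\begin{equation}\label{eq:Wu}
D\varepsilon\exp\big(D(\log\varepsilon^{-1})^{5/6}\big)
\end{equation}
for the bridge part of a given curve. The proof rests on the Gibbs property of the ensemble \cite{CH}, which is special to the narrow wedge.

Behind \eqref{eq:Wu} is the prediction that the equation forgets its initial data on a length $\ell$ after a time of order $\ell^{3/2}$. On a circle this prediction has an exact meaning, because the Brownian bridge is then the invariant law. It leads to the following question.

\medskip
\noindent{\bf Question:} Start the KPZ equation on a circle of length $\ell$ from arbitrary data. How long does it take until every event, however rare, has nearly the probability that it has for a Brownian bridge?
\medskip

We show that the answer is $\ell^{3/2}$, up to universal constants.

\subsection{The periodic KPZ equation}
Let $\ell\geq 1$ and let $\dot{\mathcal W}$ be a space-time white noise on $\R_+\times(\R/\ell\Z)$. Given a nonzero finite measure $\mu$ on $\R/\ell\Z$, let $\mathcal Z$ solve
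\begin{equation}\label{eq:SHE}
\partial_T\mathcal Z=\tfrac12\partial_X^2\mathcal Z+\mathcal Z\dot{\mathcal W},\qquad \mathcal Z(0,\cdot)=\mu .
\end{equation}
Then $\mathcal H=\log\mathcal Z$ is the Hopf--Cole solution of
$\partial_T\mathcal H=\frac12\partial_X^2\mathcal H+\frac12(\partial_X\mathcal H)^2+\dot{\mathcal W}$.
A point mass gives the narrow wedge solution, and Lebesgue measure gives the flat one. We study the scaled profile
\[
\mathfrak h_t(x):=\ell^{-1/2}\Big(\mathcal H(t\ell^{3/2},\ell x)-\mathcal H(t\ell^{3/2},0)\Big),\qquad x\in[0,1].
\]
It takes values in $C_{0,0}([0,1])$, the continuous functions that vanish at both endpoints. We write $\nu$ for the law of a standard Brownian bridge on this space.

\subsection{Main result}

\begin{theorem}\label{thm:main}
There are universal constants $C,c>0$ such that the following holds for all $\ell\geq1$, all initial data $\mu$ and all $t\geq C$. If $A\subset C_{0,0}([0,1])$ is a Borel set and $\varepsilon=\nu(A)$, then
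\[
(1-Ce^{-ct})\,\varepsilon\;\leq\;\bP(\mathfrak h_t\in A)\;\leq\;(1+Ce^{-ct})\,\varepsilon .
\]
\end{theorem}

Thus on the circle the comparison is two-sided, has no logarithmic correction, and holds for every initial condition. The next result shows that the time scale is correct.

\begin{theorem}\label{thm:lower}
There is a universal $C$ such that for all $\ell\geq1$ and $t\in(0,1]$, some initial data satisfy
$\|\mathrm{Law}(\mathfrak h_t)-\nu\|_{\mathrm{TV}}\geq 1-Ct^{1/6}$.
\end{theorem}

Let $T_{\mathrm{TV}}(\ell)$ be the first unscaled time at which the law of the profile is within $1/4$ of $\nu$ in total variation, for all $\mu$. Let $T_\infty(\ell)$ be the first time at which its density is within $1/4$ of one in $L^\infty(\nu)$, for all $\mu$.

\begin{corollary}\label{cor:mix}
For all $\ell\geq 1$,
\[
c\,\ell^{3/2}\leq T_{\mathrm{TV}}(\ell)\leq T_\infty(\ell)\leq C\ell^{3/2}.
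\]
On mean-zero functions in $L^2(\nu)$, the unscaled semigroup at time $T$ has norm at most $C\exp(-cT/\ell^{3/2})$. In particular the spectral gap is at least $c\,\ell^{-3/2}$.
\end{corollary}

\begin{remark}
The bounds in Theorem \ref{thm:main} pass to random initial data independent of the noise, and to any weak limit as $\ell\to\infty$. We do not prove a matching upper bound on the spectral gap, and we make no claim about the equation on the line.
\end{remark}

\subsection{Earlier work and the diffusive barrier}
The estimate \eqref{eq:Wu} is the positive temperature counterpart of Hammond's theorem for the Airy line ensemble \cite{Ham}. That theorem was extended to Brownian motion in \cite{CHH}, and Dauvergne \cite{Dau} showed that the density is bounded. For the KPZ fixed point on the line with general data, Sarkar and Vir\'ag \cite{SV} proved absolute continuity. Tassopoulos and Sarkar made this quantitative \cite{TS1} and proved equivalence \cite{TS2}. All of these works use the Gibbs property of a line ensemble.

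On a circle of fixed length, ergodicity of the KPZ equation is well understood. Hairer and Mattingly \cite{HM} proved the strong Feller property. Exponential convergence, in various senses, is proved in \cite{GP2,Ros,GK1}. The $L^2$ rate obtained by Gubinelli and Perkowski \cite{GP2} has order $\ell^{-2}$.

The exponent $3/2$ appears in the Bethe ansatz computation of Gwa and Spohn \cite{GS}. For TASEP on a ring, Baik and Liu \cite{BL} found the limiting fluctuations on this time scale, and Schmid and Sly \cite{SS} proved that it is the order of the total variation mixing time. For the KPZ equation, Dunlap, Gu and Komorowski \cite{DGK} determined the order of the height variance at times beyond a large multiple of $\ell^{3/2}$. We know of no earlier bound of order $\ell^{3/2}$ on the mixing time of the KPZ equation, in either norm.

Two natural approaches stop at $\ell^2$. The first uses the Dirichlet form, which is the same as for the linear equation and so cannot detect the nonlinearity. The second couples two solutions by adding a drift to the noise. Removing a height difference $w$ in time $T$ in this way costs $w^2\ell/T$ in Cameron--Martin energy, and typically $w\approx\ell^{1/2}$.

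\subsection{Resampling through the dynamics}
The nonlinearity helps because polymers avoid valleys. Consider a short arc $I$, and suppose that the profile is not concave at $I$ on a slightly larger scale. With probability bounded below, all polymers then avoid $I$, and the later solution hardly depends on the profile inside $I$. Two profiles that differ only in $I$ can therefore be coupled to agree quickly.

This fails when $I$ sits on a peak. But the time reversal of the stationary equation is the same equation for $-\mathcal H$, and under this reflection a peak becomes a valley. So two such profiles can be coupled in at least one direction of time.

Now let $\psi$ be a power of the density. Its norm decreases in time, and the decrease controls both directions at once. We conclude that if the norm decreases slowly, then $\psi$ changes little when a short arc is resampled as a Brownian bridge. This averaged statement replaces the Gibbs property. It forces $\psi$ to be close to a sparse polynomial, and a sparse polynomial cannot be too concentrated. Hence a large norm must decrease quickly, at a rate that does not depend on $\ell$.

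Several ingredients are borrowed. The overall scheme is that of Nash \cite{Nash}. Passing from overlapping transition laws to a functional inequality is familiar from \cite{LS}. We compare with stationary solutions as in \cite{BQS,CP}. The change of measure in Lemma \ref{lem:harnack} follows the ideas of \cite{HM,Wang}. Testing against an independent bridge in Section \ref{sec:fav} comes from \cite{DGK}, as does our only quantitative input about the nonlinearity, the variance bound \eqref{eq:DGK}.

\subsection{Outline}
Section \ref{sec:prelim} collects the properties of the equation that we use. Section \ref{sec:frame} states three key propositions and deduces Theorem \ref{thm:main} from them. They are proved in Sections \ref{sec:fav}, \ref{sec:resample} and \ref{sec:flat}. Theorem \ref{thm:lower} and Corollary \ref{cor:mix} are proved in Section \ref{sec:fav}. The appendix contains three lemmas on the Brownian bridge.

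\subsection{Notation}
We put $\beta=\ell^{1/2}\geq1$ and $\kappa=1/100$. The letters $C,c$ denote positive universal constants that may change from line to line. A \emph{profile} is a continuous $1$-periodic function modulo constants. We identify it with its representative in $C_{0,0}([0,1])$. We write $\|\cdot\|_p$ for the norm of $L^p(\nu)$, and $\osc_If=\max_If-\min_If$.

\section{The periodic stochastic heat equation}\label{sec:prelim}

\subsection{Basic properties}
In scaled variables, \eqref{eq:SHE} becomes
\[
\partial_tZ=(2\beta)^{-1}\partial_x^2Z+\beta^{1/2}Z\xi,
\]
where $\xi$ is a white noise on $\R_+\times(\R/\Z)$. Extend $\xi$ periodically to $x\in\R$. Let $G_{s,t}(y,x)$ be the Green's function on $\R$, from $(s,y)$ to $(t,x)$. The solution with initial height $h_0$ is
\[
h_t(x)=\beta^{-1}\log\int_\R e^{\beta h_0(y)}G_{0,t}(y,x)\,dy .
\]
For periodic data, $h_t$ modulo constants is the Markov process $\mathfrak h_t$. We denote its semigroup by $P_t$. We use the following known facts.

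\begin{enumerate}[label=\textbf{P\arabic*},leftmargin=*]
\item\label{P1} The function $G$ is positive and continuous, and $G(y+1,x+1)=G(y,x)$. It satisfies the Chapman--Kolmogorov identity and is independent over disjoint time intervals. For $y<y'$ and $x<x'$,
\begin{equation}\label{eq:TP}
G_{s,t}(y,x)\,G_{s,t}(y',x')\geq G_{s,t}(y,x')\,G_{s,t}(y',x).
\end{equation}
\item\label{P2} The law of $G_{0,t}$ is invariant under translations, under reflection, and under exchanging $x$ and $y$. For $\theta\in\R$, as processes in $(y,x)$,
\[
e^{\beta\theta(y-x)}G_{0,t}(y,x)\overset{d}{=}e^{\beta\theta^2t/2}G_{0,t}(y,x+\theta t).
\]
\item\label{P3} The law $\nu$ is invariant. If $(f_t)_{t\in\R}$ is the stationary profile process, then $(-f_{-t})_{t\in\R}$ has the same law.
\item\label{P4} Let $\cE(\varphi)=\int\!\int_0^1|\nabla\varphi(f)(x)|^2\,dx\,\nu(df)$ be the closed Dirichlet form of the $L^2(dx)$ gradient. For $\varphi\in L^2(\nu)$,
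\[
\|\varphi\|_2^2-\|P_t\varphi\|_2^2\geq\beta^{-1}\int_0^t\cE(P_s\varphi)\,ds .
\]
\item\label{P5} For Brownian bridge initial height, $\mathcal H(T,0)$ is square integrable, and its asymptotic variance satisfies
\begin{equation}\label{eq:DGK}
\lim_{T\to\infty}T^{-1}\Var\mathcal H(T,0)\leq C\ell^{-1/2}\qquad\text{for all }\ell\geq1 .
\end{equation}
In scaled variables this reads $\lim_{t\to\infty} t^{-1}\Var h_t(0)\leq C$.
\end{enumerate}

For the Green's function with periodic noise see \cite{GK2,CGS}. Inequality \eqref{eq:TP} and \ref{P2} hold for mollified noise by the Feynman--Kac formula, and they pass to the limit. For \ref{P3} see \cite{FQ,GP1}. Property \ref{P4} is the energy inequality of \cite{GP2}. For smooth $\varphi$ it is the Clark--Ocone formula for $\varphi(f_t)$, and it extends by lower semicontinuity. Property \ref{P5} is proved in \cite{DGK}.

Let $P_t^*$ be the adjoint of $P_t$ in $L^2(\nu)$. It evolves densities, and it is a contraction on every $L^p(\nu)$. By \ref{P3}, it is the semigroup $P_t$ conjugated by $f\mapsto-f$.

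\subsection{Comparison with stationary solutions}
Let $B$ be a periodically extended Brownian bridge, independent of $\xi$, with $B(0)=0$. Let $h^\theta_t$ be the solution started from $B(y)+\theta y$. By \ref{P2}, as processes in $x$,
\begin{equation}\label{eq:shear}
h^\theta_t(x)\overset{d}{=}\theta x+\tfrac12\theta^2t+h^0_t(x+\theta t).
\end{equation}
In particular $h_t^\theta(x)-h_t^\theta(0)-\theta x$ is a Brownian bridge. Let $Q_x^\theta$ be the probability measure on $\R$ with density proportional to $e^{\beta h^\theta_0(y)}G_{0,t}(y,x)$. For $\rho>0$, Markov's inequality gives
\begin{equation}\label{eq:tilt}
Q^\theta_x(y\leq a)\leq\exp\Big(\beta\big(\rho a+h_t^{\theta-\rho}(x)-h_t^\theta(x)\big)\Big).
\end{equation}
A symmetric bound holds for $Q_x^\theta(y\geq a)$.

\begin{lemma}\label{lem:compare}
Let $m$ be a nonzero compactly supported finite measure, and put $F(x)=\int G_{0,t}(y,x)\,m(dy)$.
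\begin{enumerate}
\item If $\supp m\subset(-\infty,a]$ and $Q_z^\theta(y>a)\geq\frac12$, then
\[
F(x')/F(x)\leq2e^{\beta(h_t^\theta(x')-h_t^\theta(x))}\qquad\text{for }z\leq x<x'.
\]
\item If $\supp m\subset[a,\infty)$ and $Q_z^\theta(y<a)\geq\frac12$, then
\[
F(x')/F(x)\geq\tfrac12e^{\beta(h_t^\theta(x')-h_t^\theta(x))}\qquad\text{for }x<x'\leq z.
\]
\item If $\theta<\theta'$, then $h_t^{\theta'}-h_t^\theta$ is nondecreasing.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F^>(x)$ be the contribution of $y>a$ to $e^{\beta h_t^\theta(x)}$. By \eqref{eq:TP}, both $F^>/F$ and $Q_x^\theta(y>a)=F^>(x)e^{-\beta h^\theta_t(x)}$ are nondecreasing in $x$. This proves (1), and (2) is symmetric. By \eqref{eq:TP} again, $Q^\theta_x$ is stochastically increasing in $x$. Since $e^{\beta(h_t^{\theta'}-h_t^\theta)(x)}=\int e^{\beta(\theta'-\theta)y}Q_x^\theta(dy)$, (3) follows.
\end{proof}

\subsection{Removing a small discrepancy}

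\begin{lemma}\label{lem:harnack}
Let $f,f'$ be continuous periodic functions with $\sup|f-f'|\leq\eta$. Let $\tau>0$ and $K=4\beta\eta^2/\tau$. Then for all bounded $\varphi$,
\[
(P_\tau\varphi(f))^2\leq e^KP_\tau(\varphi^2)(f'),
\qquad\text{and}\qquad
\|P_\tau(f,\cdot)-P_\tau(f',\cdot)\|_{\mathrm{TV}}\leq(e^K-1)^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $m=\lceil\beta\eta\rceil$. For $0\leq i\leq m$, let $Z_i$ be the solution started from $\exp(\beta f+\frac im\beta(f'-f))$, all with the same noise. By linearity and positivity, $|\log(Z_{i+1}/Z_i)|\leq\beta\eta/m\leq1$ at all times.

For $t\in[i\tau/m,(i+1)\tau/m]$ put $\chi=mt/\tau-i$ and $\tilde Z=(1-\chi)Z_i+\chi Z_{i+1}$. Then $\tilde Z$ starts from $e^{\beta f}$ and equals $Z_m$ at time $\tau$. It solves the equation with noise $\xi+b$, where
\[
b=\beta^{-1/2}\,\frac m\tau\,\frac{Z_{i+1}-Z_i}{\tilde Z},\qquad |b|\leq\frac{2\beta^{1/2}\eta}{\tau}.
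\]
The drift $b$ is adapted and $\iint b^2\leq K$. By Girsanov's theorem, $\xi+b$ is a white noise under a measure whose density $L$ satisfies $\E L^2\leq e^K$. Hence $P_\tau\varphi(f)=\E[L\,\varphi(\beta^{-1}\log Z_m(\tau))]$. Both claims follow from the Cauchy--Schwarz inequality.
\end{proof}

\section{Proof framework for Theorem \ref{thm:main}}\label{sec:frame}

\subsection{Roughness, resampling and dissipation}
A dyadic interval $J\subset[0,1]$ has level $k_J$ if $|J|=2^{-k_J}$. The \emph{roughness} of a profile is
\[
W(f):=0\vee\sup_{\cP}\sum_{I\in\cP}\left(\frac{(\osc_If-\beta^{-1})_+^2}{|I|}-C_0\right).
\]
The supremum is over finite partitions of $[0,1]$ into dyadic intervals, and $C_0$ is the universal constant of Lemma \ref{lem:V}. A family $\mathcal J$ of non-overlapping dyadic intervals extends to a partition with at most $1+\sum_{J\in\mathcal J}k_J$ intervals. Hence
\begin{equation}\label{eq:family}
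\sum_{J\in\mathcal J}\frac{(\osc_Jf-\beta^{-1})_+^2}{|J|}\leq W(f)+C_0\Big(1+\sum_{J\in\mathcal J}k_J\Big).
\end{equation}

From now on $n\geq4$ is a power of two. Let $\cI_n$ be the set of the $2n$ arcs of $\R/\Z$ of length $1/n$ with endpoints in $(2n)^{-1}\Z$. It consists of the dyadic grid and its shift by half a step. Given an arc $I$, sample $f$ from $\nu$, and obtain $f'$ by resampling $f$ on $I$ as a Brownian bridge with the same endpoint values. For $\psi\in L^2(\nu)$ put
\[
\Inf_I(\psi):=\tfrac12\E\big(\psi(f)-\psi(f')\big)^2,\qquad S_n(\psi):=\sum_{I\in\cI_n}\Inf_I(\psi).
\]
With $(f_t)$ the stationary process, define the two-sided \emph{dissipation} and its rate by
\begin{align*}
\cD_\tau(\psi)&:=\E\Var\big(\psi(f_0)\,\big|\,f_\tau\big)+\E\Var\big(\psi(f_0)\,\big|\,f_{-\tau}\big)
=2\|\psi\|_2^2-\|P_\tau^*\psi\|_2^2-\|P_\tau\psi\|_2^2,\\
\cR(\psi)&:=\sup_{0<\tau\leq1/3}\tau^{-1}\cD_\tau(\psi).
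\end{align*}

\begin{lemma}\label{lem:diss}
Let $p\in(1,2]$ and $q\in L^p(\nu)$, with $q\geq0$ unless $p=2$. Put $q_s=P_s^*q$ and $N(s)=\|q_s\|_p^p$. Then for $0<\tau\leq s$,
\[
(p-1)\,\cD_\tau\big(q_s^{p/2}\big)\leq N(s-\tau)-N(s+\tau).
\]
\end{lemma}

\begin{proof}
For $a,b\geq0$, the weighted arithmetic--geometric mean inequality gives
\[
a^p-b^p-pb^{p-1}(a-b)\geq(p-1)(a^{p/2}-b^{p/2})^2 .
\]
For $p=2$ this is an identity for all real $a,b$. Take $a=q_s(f_0)$ and $b=q_{s+\tau}(f_\tau)=\E[a\,|\,f_\tau]$. This gives
\[
N(s)-N(s+\tau)\geq(p-1)\E\big(q_s^{p/2}(f_0)-q_{s+\tau}^{p/2}(f_\tau)\big)^2\geq(p-1)\E\Var\big(q_s^{p/2}(f_0)\,\big|\,f_\tau\big).
\]
Taking instead $a=q_{s-\tau}(f_{-\tau})$ and $b=q_s(f_0)$ bounds the other conditional variance by $(N(s-\tau)-N(s))/(p-1)$.
\end{proof}

We will choose $s$ by the Hardy--Littlewood weak type inequality, in the following form. If $u$ is nonincreasing on $[0,T]$, then some $s\in[T/3,2T/3]$ satisfies
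\begin{equation}\label{eq:HL}
u(s-\tau)-u(s+\tau)\leq C\,\frac{u(0)-u(T)}{T}\,\tau\qquad\text{for all }\tau\leq T/3 .
\end{equation}

\subsection{Three key propositions}
The first proposition says that profiles become favorable in unit time, whatever the initial data.

\begin{proposition}\label{prop:fav}
For all $\ell\geq 1$, all $\mu$ and all $t\geq1$, we have $\E\,e^{cW(\mathfrak h_t)}\leq C$.
\end{proposition}

The second is our substitute for the Gibbs property. Part (1) is the diffusive bound. Part (2) is uniform in $\ell$.

\begin{proposition}\label{prop:resample}
Let $\psi\in L^2(\nu)$.
\begin{enumerate}
\item For every $n$, we have $S_n(\psi)\leq\beta n^{-2}\cR(\psi)$.
\item For every $n\geq C$,
\[
S_n(\psi)\leq Cn^{-\kappa}\cR(\psi)+C\int\psi^2b_n\,d\nu .
\]
Here $b_n\geq0$ does not depend on $\psi$, and satisfies $b_n\leq Cn^{-\kappa}(1+W)$ and $\int b_n\,d\nu\leq Cn^{-3}$.
\end{enumerate}
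\end{proposition}

The third says that a function that dissipates slowly is not too concentrated. What matters is that the exponent $1-\kappa/2$ is less than one.

\begin{proposition}\label{prop:flat}
Let $C\leq\Lambda\leq\beta^2$. Suppose that $\|\psi\|_2=1$ and $\cR(\psi)+\int\psi^2(1+W)\,d\nu\leq\Lambda$. Then
\[
\int\psi^2\,\one\big\{\psi^2\leq\exp(W+\Lambda^{1-\kappa/2})\big\}\,d\nu\geq\tfrac12 .
\]
\end{proposition}

\begin{proof}[{\bf Proof of Theorem \ref{thm:main}}]
Fix $\ell$ and $\mu$. Let $\gamma\in(0,1)$ be a small universal constant, and let $p_t$ denote the density of $\mathfrak h_t$ with respect to $\nu$.

\medskip\noindent\underline{Step 1}: \emph{A bound that depends on $\ell$.}
Let $f$ be a profile. Apply Lemma \ref{lem:harnack} with $\tau=1$ and $\eta=5$, and integrate over the profiles $f'$ within distance $5$ of $f$. By the invariance of $\nu$ and Lemma \ref{lem:ball},
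\[
(P_1\varphi(f))^2\leq e^{C(\beta+W(f))}\|\varphi\|_2^2 .
\]
So $P_1(f,\cdot)$ has a density whose $L^2$ norm is at most $e^{C(\beta+W(f))}$. By interpolation with $L^1$, its $L^{1+\gamma}$ norm is at most $e^{C\gamma(\beta+W(f))}$. Now average over $f=\mathfrak h_1$. If $\gamma$ is small, Proposition \ref{prop:fav} shows that $p_2$ exists and that
\begin{equation}\label{eq:start}
\int p_2^{1+\gamma}\,d\nu\leq e^{\gamma M_0/4},\qquad M_0:=C_1\beta,
\end{equation}
with $C_1$ universal. We fix such a $\gamma$, also requiring $\E e^{\gamma W(\mathfrak h_t)}\leq C$ for $t\geq 1$.

\medskip\noindent\underline{Step 2}: \emph{Large norms decrease quickly.}
We claim that the following holds for a universal constant $M_*$. Let $M_*\leq M\leq M_0$, let $t\geq2$, and let $0\leq q\leq p_t\wedge e^M$. Then
\begin{equation}\label{eq:step}
\int(P_T^*q)^{1+\gamma}\,d\nu\leq e^{\gamma M/4},\qquad T:=M^{-\kappa/4}.
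\end{equation}

Put $q_s=P^*_sq$ and $N(s)=\int q_s^{1+\gamma}d\nu$. Note that $q_s\leq p_{t+s}\wedge e^M$, so $N(0)\leq e^{\gamma M}$. Suppose that \eqref{eq:step} fails. Then $N>e^{\gamma M/4}$ on $[0,T]$, and $\log N$ decreases by at most $M$ there.

Choose $s$ by applying \eqref{eq:HL} to $\log N$, and put $\psi=(q_s^{1+\gamma}/N(s))^{1/2}$. For $\tau\leq T/(3M)$, Lemma \ref{lem:diss} gives $\cD_\tau(\psi)\leq C\tau M/T$. For larger $\tau$ the same bound holds because $\cD_\tau(\psi)\leq2$. Thus $\cR(\psi)\leq CM^{1+\kappa/4}$. Also, for a large universal constant $C'$, Proposition \ref{prop:fav} gives
\[
\int\psi^2W\,d\nu\leq C'M+e^{\gamma M}\int p_{t+s}\,W\,\one\{W>C'M\}\,d\nu\leq CM .
\]
Take $\Lambda=CM^{1+\kappa/4}$. Since $\beta\geq M/C_1$, we have $\Lambda\leq\beta^2$ when $M_*$ is large. So Proposition \ref{prop:flat} applies. With $m=\Lambda^{1-\kappa/2}\leq CM^{1-\kappa/4}$, it gives
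\[
\frac{N(s)}2\leq\int q_s^{1+\gamma}\,\one\big\{q_s^{1+\gamma}\leq N(s)e^{m+W}\big\}\,d\nu
\leq\big(N(s)e^m\big)^{\frac\gamma{1+\gamma}}\int p_{t+s}\,e^{\gamma W}d\nu .
\]
The last integral is at most $C$. Hence $N(s)\leq Ce^{\gamma m}$, which is less than $e^{\gamma M/4}$ when $M_*$ is large. This contradiction proves \eqref{eq:step}.

\medskip\noindent\underline{Step 3}: \emph{A bound that does not depend on $\ell$.}
Put $M_j=2^{-j}M_0$ and $q^{(0)}=p_2$. Suppose that $q^{(j)}$ has been defined, that it lies below the density at the current time, and that $\int(q^{(j)})^{1+\gamma}d\nu\leq e^{\gamma M_j/4}$. If $M_{j+1}<M_*$ we stop. Otherwise let $e_j=q^{(j)}\one\{q^{(j)}>e^{M_{j+1}}\}$. Then
\[
\int e_j^{1+\gamma/4}\,d\nu\leq e^{-3\gamma M_j/8}\,e^{\gamma M_j/4}=e^{-\gamma M_j/8}.
\]
Obtain $q^{(j+1)}$ by evolving $q^{(j)}-e_j$ for time $M_{j+1}^{-\kappa/4}$. By \eqref{eq:step}, the hypothesis holds at step $j+1$. It holds at step $0$ by \eqref{eq:start}.

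The total time used is at most $2+\sum_{j:M_j\geq M_*}M_j^{-\kappa/4}$, which is bounded by a universal constant $t_0$. The density $p_{t_0}$ is the sum of the evolutions of the $e_j$ and of the last $q^{(j)}$. The latter has bounded $L^{1+\gamma}$ norm. Therefore
\begin{equation}\label{eq:Lp}
\|p_{t_0}\|_{1+\gamma/4}\leq C+\sum_{j:M_j\geq M_*}e^{-\gamma M_j/16}\leq C .
\end{equation}

\medskip\noindent\underline{Step 4}: \emph{Ultracontractivity.}
Bound \eqref{eq:Lp} holds for all initial data. So $P^*_{t_0}$ maps $L^1$ to $L^{1+\gamma/4}$ with norm at most $C$. It is also a contraction on $L^\infty$. By the Riesz--Thorin theorem it maps $L^a$ to $L^{a(1+\gamma/4)}$ with norm at most $C$, for every $a\geq1$. Iterating, we find a universal $t_1$ such that $\|p_{t_1}\|_2\leq C$ for all initial data. This says that $P_{t_1}$ maps $L^2$ to $L^\infty$ with norm at most $C$. By \ref{P3}, the same holds for the adjoint:
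\begin{equation}\label{eq:ultra}
\|P^*_{t_1}\|_{L^2\to L^\infty}\leq C .
\end{equation}

\medskip\noindent\underline{Step 5}: \emph{Contraction.}
Let $q$ have mean zero and $\|q\|_2=1$, and put $\epsilon=1-\|P^*_{t_1+1}q\|_2^2$. Use \eqref{eq:HL} on $[t_1,t_1+1]$, and Lemma \ref{lem:diss} with $p=2$. They give $s\in[t_1,t_1+1]$ such that $\psi=P^*_sq$ has $\cR(\psi)\leq C\epsilon$. By \eqref{eq:ultra}, $\|\psi\|_\infty\leq C$. Lemma \ref{lem:grids} and Proposition \ref{prop:resample}(2) now give
\[
1-\epsilon\leq\|\psi\|_2^2\leq n^2S_n(\psi)\leq Cn^2\epsilon+Cn^{-1}.
\]
Taking $n$ to be a large universal constant shows that $\epsilon\geq c$. Hence
\begin{equation}\label{eq:gap}
\|P^*_tq\|_2\leq Ce^{-ct}\|q\|_2\qquad\text{for all $t\geq 0$ and all $q$ of mean zero.}
\end{equation}
For $t\geq2t_1$ we have $p_t-1=P^*_{t_1}P^*_{t-2t_1}(p_{t_1}-1)$. By \eqref{eq:ultra} and \eqref{eq:gap}, $\|p_t-1\|_\infty\leq Ce^{-ct}$. This is the theorem.
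\end{proof}

\section{Favorable profiles}\label{sec:fav}

We first bound the fluctuations of the stationary solution. We then use these bounds to prove Proposition \ref{prop:fav} and Theorem \ref{thm:lower}.

\subsection{Stationary fluctuations}
In this subsection $h_t=h^0_t$. By stationarity, $\E h_t(0)=vt$ for a constant $v=v(\beta)$. Put
\[
Y_t=h_t(0)-vt,\qquad w_t=h_t-h_0 .
\]

\begin{lemma}\label{lem:fluct}
For $t\in(0,1]$ the following hold.
\begin{enumerate}
\item $\bP(|Y_t|>u)\leq Ce^{-cu}$ for all $u>0$.
\item $\E(w_t(x)-w_t(0))^2\leq Ct^{1/2}$ for all $x$.
\item $\E Y_t^2\leq Ct^{1/5}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g$ be a Brownian bridge independent of everything else. For a periodic function $f$ put
\[
\Psi(f)=\E_g\Big[\beta^{-1}\log\int_0^1e^{\beta(f+g)}dx\Big].
\]
This functional is monotone and commutes with the addition of constants. So $X_t:=\Psi(h_t)-\Psi(h_0)-vt$ is continuous in $t$ and satisfies
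\begin{equation}\label{eq:XY}
|X_t-Y_t|\leq\osc w_t\leq\osc h_0+\osc h_t .
\end{equation}

For $s<t$, let $\tilde g(y)=\beta^{-1}\log\int_\R G_{s,t}(y,x)e^{\beta g(x)}dx$. By \ref{P1},
\begin{equation}\label{eq:dual}
\Psi(h_t)=\E_g\Big[\beta^{-1}\log\int_0^1e^{\beta(h_s+\tilde g)}dy\Big].
\end{equation}
The function $\tilde g$ is independent of the past $\mathcal F_s$. By \ref{P2} it has the law of $h_{t-s}$. Thus $\tilde g-\tilde g(0)$ is a bridge and $\E\tilde g(0)=v(t-s)$. It follows that $X$ is a martingale. Its increments are stationary, so $\E X_t^2$ is linear in $t$. By \eqref{eq:XY} and \ref{P5},
\begin{equation}\label{eq:X}
\E X_t^2\leq Ct .
\end{equation}
In particular $\E Y_t^2\leq C$ for $t\leq1$.

(1) Compare both \eqref{eq:dual} and $\Psi(h_s)$ with $\beta^{-1}\log\int_0^1 e^{\beta h_s}$. This gives
\[
|X_t-X_s|\leq\E_g\big[\,|\tilde g(0)-v(t-s)|+\osc\tilde g+\osc g\,\big].
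\]
The right side is independent of $\mathcal F_s$, and its second moment is bounded for $t-s\leq1$. So $X$ has bounded BMO norm on $[0,1]$. The John--Nirenberg inequality for continuous martingales \cite{Kaz} gives $\E e^{c|X_t|}\leq C$. Now (1) follows from \eqref{eq:XY}, since $h_0$ and $h_t$ are bridges up to constants.

(2) For $\theta>0$, Jensen's inequality gives
\[
\theta\int|y|\,Q^0_0(dy)\leq\beta^{-1}\log\big(e^{\beta(h_t^\theta(0)-h_t(0))}+e^{\beta(h_t^{-\theta}(0)-h_t(0))}\big).
\]
By \eqref{eq:shear} and (1), the right side has expectation at most $\theta^2t+C$. Take $\theta=t^{-1/2}$ and use translation invariance. We get $\E\int|y-z|\,Q^0_z(dy)\leq Ct^{1/2}$ for every $z$.

The covariance $\Gamma(y,x)=\E B(y)B(x)$ is $1$-Lipschitz in $y\in\R$. The derivative of $h_t(z)$ with respect to $B$ is the measure $Q^0_z$. Gaussian integration by parts therefore gives
\[
\Cov\big(h_t(z),B(x)\big)=\E\int\Gamma(y,x)\,Q^0_z(dy)=\Gamma(z,x)+O(t^{1/2}).
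\]
Both $h_t(x)-h_t(0)$ and $B(x)$ are centered with variance $\Gamma(x,x)$. By the last display their covariance is $\Gamma(x,x)+O(t^{1/2})$. Their difference is $w_t(x)-w_t(0)$, so (2) follows.

(3) Apply (2) at $m=\lceil t^{-1/4}\rceil$ equally spaced points. Between these points, use the modulus of continuity of the bridges $h_0$ and $h_t$. This gives
\[
\E(\osc w_t)^2\leq Cmt^{1/2}+Cm^{-1}\log(2m)\leq Ct^{1/5}.
\]
Combine this with \eqref{eq:XY} and \eqref{eq:X}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:fav}}
By the Markov property we may take $t=1$. View the scaled initial measure as a measure $m$ on $[0,1)$. Put $F_0(x)=\int G_{0,1}(y,x)\,m(dy)$. The periodic solution is $F(x)=\sum_{j\in\Z}F_0(x+j)$, and $\mathfrak h_1=\beta^{-1}\log F$ up to a constant.

Let $d\geq C$, and suppose that $z+\theta-a=d$. Take $\rho=d$ in \eqref{eq:tilt}. By \eqref{eq:shear} and Lemma \ref{lem:fluct}(1), the exponent there is $\beta$ times the sum of $-d^2/2$ and a variable with exponential tails. Hence $Q^\theta_z(y>a)\geq\frac12$ with probability at least $1-Ce^{-cd^2}$. The symmetric statement holds when $z+\theta-a=-d$. With $\lambda=2d+7$, it follows that
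\[
Q^\lambda_{-d-6}(y>1)\geq\tfrac12\qquad\text{and}\qquad Q^3_{-d-3}(y<0)\geq\tfrac12
\]
both hold with probability at least $1-Ce^{-cd^2}$. Assume that they do.

We have $h^3_1(x+1)-h^3_1(x)=3$. So Lemma \ref{lem:compare}(2) gives $F_0(x)\leq F_0(x+1)/10$ for $x\leq-d-4$. Let $0\leq x<x'\leq1$. Dropping the terms with $x'+j<-d-5$ from $F(x')$ then loses a factor of at most $10/9$. To each remaining term we apply Lemma \ref{lem:compare}(1) with $\theta=\lambda$. Since the increments of $h_1^\lambda$ are periodic,
\[
F(x')\leq\tfrac{20}9\,e^{\beta(h_1^\lambda(x')-h_1^\lambda(x))}F(x).
\]
Thus there is a Brownian bridge $B^+$ such that
\[
\mathfrak h_1(x')-\mathfrak h_1(x)\leq\lambda(x'-x)+B^+(x')-B^+(x)+\beta^{-1},\qquad0\leq x<x'\leq1 .
\]
By reflection there is a matching lower bound, with $-\lambda$, $-\beta^{-1}$ and another bridge $B^-$. So with probability at least $1-Ce^{-cd^2}$, every interval $I\subset[0,1]$ satisfies
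\[
\osc_I\mathfrak h_1-\beta^{-1}\leq\lambda|I|+\osc_IB^++\osc_IB^- .
\]
With $V$ as in Lemma \ref{lem:V}, this gives
\[
W(\mathfrak h_1)\leq3\lambda^2+3V(B^+)+3V(B^-).
\]
Given a large $u$, take $d=c\,u^{1/2}$. Then $\bP(W(\mathfrak h_1)>u)\leq Ce^{-cu}$, which proves the proposition. \qed

\subsection{The lower bound}

\begin{proof}[{\bf Proof of Theorem \ref{thm:lower}}]
For the stationary process, Lemma \ref{lem:fluct}(2) gives $\E(f_t(\frac12)-f_0(\frac12))^2\leq Ct^{1/2}$. So there is a deterministic profile $f$ such that the solution started from $f$ satisfies $\E(\mathfrak h_t(\frac12)-f(\frac12))^2\leq Ct^{1/2}$. Let $A$ be the set of profiles whose value at $\frac12$ is within $t^{1/6}$ of $f(\frac12)$. Chebyshev's inequality gives $\bP(\mathfrak h_t\in A)\geq1-Ct^{1/6}$, while $\nu(A)\leq Ct^{1/6}$.
\end{proof}

\begin{proof}[{\bf Proof of Corollary \ref{cor:mix}}]
The first statement follows from Theorems \ref{thm:main} and \ref{thm:lower}. The second is \eqref{eq:gap}.
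\end{proof}

\section{Proof of Proposition \ref{prop:resample}}\label{sec:resample}

\subsection{Very short arcs}
As $s\to0$ we have $P_s\psi\to\psi$ in $L^2(\nu)$. So \ref{P4} and the lower semicontinuity of $\cE$ give $\cE(\psi)\leq\beta\cR(\psi)$. The covariance operator of a bridge on an arc of length $1/n$ has norm $(\pi n)^{-2}$ on $L^2(dx)$. The Gaussian Poincar\'e inequality therefore gives
\[
\Inf_I(\psi)\leq(\pi n)^{-2}\int\!\!\int_I|\nabla\psi|^2\,dx\,d\nu .
\]
The arcs of $\cI_n$ cover the circle twice, and (1) follows.

If $n\geq\beta^{2/3}$, then $\beta n^{-2}\leq n^{-1/2}$. In this case (2) follows from (1), with $b_n=0$. For the rest of the section we assume
\[
\beta\geq n^{3/2}.
\]
We set
\[
\delta=n^{-1},\qquad\tau=n^{-1.01},\qquad\lambda=n^{0.48},
\]
and we let $r$ be the power of two in $(\frac12n^{-0.99},n^{-0.99}]$. Thus $n\tau=n^{-\kappa}$, and $r/\delta$ has order $n^\kappa$. The notation $o(\cdot)$ refers to $n\to\infty$, uniformly in $\beta\geq n^{3/2}$.

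\subsection{A valley in the kernel}

\begin{lemma}\label{lem:valley}
Let $I=[0,\delta]$ and $g(z)=\beta^{-1}\log G_{0,\tau}(z,0)$. For $n\geq C$,
\[
\bP\Big(\min_{(I-r)\cup(I+r)}g\;\geq\;\max_Ig+6\sqrt r\Big)\geq c .
\]
\end{lemma}

\begin{proof}
By \ref{P2} we may take $g(z)=\beta^{-1}\log G_{0,\tau}(0,z)$ instead. Apply \eqref{eq:tilt} at time $\tau$ with $\rho=\lambda/2$:
\[
Q^\lambda_{-2r}(y\leq0)\leq\exp\Big(\beta\big(h_\tau^{\lambda/2}(-2r)-h_\tau^\lambda(-2r)\big)\Big).
\]
By \eqref{eq:shear} and Lemma \ref{lem:fluct}(3), the difference in the exponent equals $\lambda r-\frac38\lambda^2\tau$ plus an error. The error has $L^2$ norm at most $C(\tau^{1/10}+(\lambda\tau)^{1/2})\leq Cn^{-0.1}$. Now $\lambda^2\tau=n^{-0.05}$ and $\lambda r\leq n^{-0.51}$, and $\beta\lambda^2\tau\to\infty$. Hence $Q^\lambda_{-2r}(y>0)\geq\frac12$ with probability $1-o(1)$. By symmetry the same holds for $Q^{-\lambda}_{2r}(y<0)$.

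On these two events, Lemma \ref{lem:compare} with $m=\delta_0$ shows that for $-2r\leq x<x'\leq2r$,
\[
h_\tau^{-\lambda}(x')-h_\tau^{-\lambda}(x)-\beta^{-1}\leq g(x')-g(x)\leq h_\tau^\lambda(x')-h_\tau^\lambda(x)+\beta^{-1}.
\]
The function $h^\lambda_\tau-h_\tau^{-\lambda}$ is nondecreasing. Its expected increment over $[-2r,2r]$ is $8\lambda r$, which is $o(\sqrt r)$ because $\lambda^2r\leq n^{-0.03}$. Also $\beta^{-1}=o(\sqrt r)$. So on $[-2r,2r]$ the increments of $g$ differ from those of $h_\tau^\lambda$ by $o(\sqrt r)$, uniformly and in probability.

The function $h_\tau^\lambda$ is a bridge plus a line of slope $\lambda$. Consequently $r^{-1/2}(g(r\,\cdot)-g(0))$ converges in law on $[-2,2]$ to a two-sided Brownian motion. Since $\delta/r\to0$, the probability in the lemma converges to the probability that this Brownian motion exceeds $6$ at both $1$ and $-1$. That probability is positive.
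\end{proof}

\subsection{Coupling forward or backward in time}
Let $I=[y,y+\delta]\in\cI_n$, and let $f,f'$ be periodic functions that agree off the interior of $I$. Put
\[
\theta=\frac{f(y+r)-f(y-r)}{2r}.
\]
We call the pair $(f,f')$ \emph{good} if the following two conditions hold.
\begin{enumerate}[label=\textbf{G\arabic*},leftmargin=*]
\item\label{G1} Both $f$ and $f'$ have oscillation at most $\sqrt r$ on each of $I$, $I-r$ and $I+r$.
\item\label{G2} $|\theta|\delta\leq\sqrt r$.
\end{enumerate}
This notion is symmetric in $f$ and $f'$. It is also invariant under $(f,f')\mapsto(-f,-f')$.

\begin{lemma}\label{lem:overlap}
Let $n\geq C$ and let $(f,f')$ be good. Then
\[
\|K(f,\cdot)-K(f',\cdot)\|_{\mathrm{TV}}\leq1-c
\]
for at least one of the two kernels $K=P_{2\tau}$ and $K=P^*_{2\tau}$.
\end{lemma}

\begin{proof}
By translation invariance take $y=0$. Replacing the pair by its negative exchanges the two kernels. So it suffices to treat $K=P_{2\tau}$ under the assumption
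\[
f(r)+f(-r)\geq2f(0).
\]
This assumption says that $f(\pm r)\mp\theta r\geq f(0)$. By \ref{G1} and \ref{G2},
\begin{align*}
f(z)-\theta z&\geq f(0)-2\sqrt r\qquad\text{on }I\pm r,\\
\max\{f(z),f'(z)\}-\theta z&\leq f(0)+2\sqrt r\qquad\text{on }I .
\end{align*}
Write $G=G_{0,\tau}$ and $x_0=-\theta\tau$. By \ref{P2}, the function $z\mapsto\beta^{-1}\log G(z,x_0)+\theta z$ has the law of $g$, up to an additive constant. With probability at least $c$, it satisfies the event of Lemma \ref{lem:valley}. On that event, for $z\in I$ and for both signs,
\begin{equation}\label{eq:beat}
e^{\beta\max\{f(z),f'(z)\}}G(z,x)\leq e^{-2\beta\sqrt r}\,e^{\beta f(z\pm r)}G(z\pm r,x)
\end{equation}
holds at $x=x_0$. By \eqref{eq:TP}, the inequality with the plus sign extends to all $x\geq x_0$. The inequality with the minus sign extends to all $x\leq x_0$.

Integrate \eqref{eq:beat} over $z\in I$, apply it at the points $x-j$, and sum over $j\in\Z$. By periodicity we obtain, for every $x$,
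\[
\int_{I+\Z}e^{\beta\max\{f,f'\}}G(z,x)\,dz\leq e^{-2\beta\sqrt r}\int_{\R\setminus(I+\Z)}e^{\beta f}G(z,x)\,dz .
\]
The integral on the right is the same for $f$ and $f'$. So the solutions $h,h'$ started from $f,f'$ with the same noise satisfy
\[
\sup|h_\tau-h'_\tau|\leq\eta:=\beta^{-1}e^{-2\beta\sqrt r}.
\]
Since $\beta\sqrt r\geq n/2$, we have $\beta\eta^2/\tau=o(1)$. By Lemma \ref{lem:harnack}, the two solutions can then be coupled to agree at time $2\tau$ with conditional probability $1-o(1)$.
\end{proof}

\subsection{Summing over arcs}
Let $K$ be one of the two kernels. Let $a_K$ be the conditional expectation of $\psi(f_0)$ given $f_{2\tau}$ if $K=P_{2\tau}$, and given $f_{-2\tau}$ if $K=P^*_{2\tau}$. Put
\[
U(f)=\sum_K\int(\psi(f)-a_K)^2\,dK(f,\cdot),\qquad\text{so that}\qquad\int U\,d\nu=\cD_{2\tau}(\psi).
\]
For a good pair, Lemma \ref{lem:overlap} gives a kernel $K$ for which the measure $K(f,\cdot)\wedge K(f',\cdot)$ has mass at least $c$. Integrate the inequality
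\[
(\psi(f)-\psi(f'))^2\leq2(\psi(f)-a_K)^2+2(\psi(f')-a_K)^2
\]
against this measure. The result is $(\psi(f)-\psi(f'))^2\leq C(U(f)+U(f'))$.

Now let $(f,f')$ be the random pair in the definition of $\Inf_I$. It is exchangeable and has marginals $\nu$. Therefore
\[
\Inf_I(\psi)\leq C\cD_{2\tau}(\psi)+2\E\big[\psi(f)^2\one\{(f,f')\text{ is not good}\}\big].
\]
Define
\[
b_n(f)=\sum_{I\in\cI_n}\bP\big((f,f')\text{ is not good for }I\,\big|\,f\big).
\]
Since $n\cD_{2\tau}(\psi)\leq2n^{-\kappa}\cR(\psi)$, summing over $I$ gives the inequality in (2).

It remains to bound $b_n$. Call $I$ \emph{rough} for $f$ if \ref{G2} fails, or if $f$ has oscillation greater than $\sqrt r/2$ on one of $I$, $I-r$, $I+r$. If $I$ is not rough, then the pair fails to be good only when the new bridge has oscillation at least $\sqrt r/2$. Hence
\[
b_n(f)\leq\#\{I\in\cI_n\text{ rough for }f\}+Cne^{-cr/\delta}.
\]
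Under $\nu$, a given arc is rough with probability at most $Ce^{-cr/\delta}$. So $\int b_n\,d\nu\leq Cn^{-3}$.

For the pointwise bound we count the two kinds of rough arcs. Let $m_1$ be the number of dyadic intervals of length $\delta/2$ on which $f$ oscillates by more than $\sqrt r/4$. Each arc of $\cI_n$ is a union of two intervals of this length, so at most $Cm_1$ arcs are rough because of an oscillation. By \eqref{eq:family},
\[
c\,m_1r/\delta\leq W(f)+C(1+m_1\log n).
\]
For large $n$ this gives $m_1\leq C(1+W(f))\delta/r$.

If \ref{G2} fails, then $[y-r,y+r]$ meets a dyadic interval of length $r$ on which $f$ oscillates by more than $r^{3/2}/(2\delta)$. By \eqref{eq:family} there are at most $C(1+W(f))\delta^2/r^2$ such intervals. Each of them accounts for at most $Cr/\delta$ arcs.

Altogether $b_n\leq C(1+W)\delta/r\leq Cn^{-\kappa}(1+W)$. The proof is complete. \qed

\section{Proof of Proposition \ref{prop:flat}}\label{sec:flat}

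We use the L\'evy--Ciesielski expansion $f=\sum_J\zeta_Je_J$. Here $J$ ranges over dyadic intervals, and $e_J$ is the tent function on $J$ with $\int(e_J')^2=1$. Under $\nu$ the coefficients $\zeta_J$ are independent standard Gaussians. Write
\[
\psi=\sum_\alpha\hat\psi_\alpha H_\alpha,\qquad H_\alpha=\prod_JH_{\alpha_J}(\zeta_J),
\]
where $H_m$ are the orthonormal Hermite polynomials. We regard $\hat\psi_\alpha^2$ as a probability distribution on multi-indices. We first show that it concentrates on a small set.

By Proposition \ref{prop:resample} and the hypothesis, for $n\geq C$,
\begin{equation}\label{eq:Sn}
S_n(\psi)\leq\min\{Cn^{-\kappa}\Lambda,\ \beta n^{-2}\Lambda\}.
\end{equation}
Resampling the bridge on a dyadic interval $I$ resamples exactly the coefficients $\zeta_J$ with $J\subset I$. Hence
\begin{equation}\label{eq:count}
\sum_\alpha\hat\psi_\alpha^2\;\#\big\{\text{dyadic }I:|I|=1/n,\ \alpha_J\neq0\text{ for some }J\subset I\big\}\leq S_n(\psi).
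\end{equation}
Put $\epsilon=1/64$. We discard three sets of multi-indices.

\medskip\noindent\emph{Fine coordinates.}
By \eqref{eq:Sn} we can choose $n_1$ with
\[
S_{n_1}(\psi)\leq\epsilon,\qquad n_1\leq C\min\{\Lambda^{1/\kappa},(\beta\Lambda)^{1/2}\}.
\]
Since $\Lambda\leq\beta^2$ and $\Lambda$ is large, $n_1\leq\beta^2$. By \eqref{eq:count}, the multi-indices whose support contains some $J$ with $|J|\leq1/n_1$ have mass at most $\epsilon$.

\medskip\noindent\emph{High degrees.}
By Lemma \ref{lem:grids} with $n=n_1$, the multi-indices with $\sum_J\alpha_J\geq n_1^2$ have mass at most $2\epsilon$.

\medskip\noindent\emph{Large supports.}
Let $n_0$ be a power of two within a factor $2$ of $\Lambda^{1/(1+\kappa)}$. Sum \eqref{eq:count} over the powers of two $n\geq n_0$. By \eqref{eq:Sn}, the mean number of $J\in\supp\alpha$ with $|J|\leq1/n_0$ is at most $Cn_0^{-\kappa}\Lambda$. There are fewer than $n_0$ longer intervals. By Markov's inequality, there is an integer $s\leq C\Lambda^{1/(1+\kappa)}$ such that the multi-indices with $|\supp\alpha|>s$ have mass at most $\epsilon$.

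\medskip
Let $\mathcal A$ be the set of remaining multi-indices, and put $\psi_0=\sum_{\alpha\in\mathcal A}\hat\psi_\alpha H_\alpha$. Then
\[
\|\psi-\psi_0\|_2^2\leq\tfrac1{16},\qquad|\mathcal A|\leq n_1^{3s}.
\]

Next we bound $\psi_0$ pointwise. Fix $\alpha\in\mathcal A$. Let $\cP$ be the partition obtained by bisecting every $J\in\supp\alpha$ and every dyadic interval that contains such a $J$. It has at most $1+s\log_2n_1$ intervals, each of length at least $1/n_1\geq\beta^{-2}$. The linear interpolation of $f$ on $\cP$ has Dirichlet energy $\sum\zeta_J^2$, where the sum is over the bisected intervals. Therefore
\[
\sum_{J\in\supp\alpha}\zeta_J^2\leq\sum_{I\in\cP}\frac{(\osc_If)^2}{|I|}
\leq\sum_{I\in\cP}\left(\frac{2(\osc_If-\beta^{-1})_+^2}{|I|}+2\right)\leq2W(f)+Cs\log\Lambda .
\]
Cram\'er's inequality gives $H_m(x)^2\leq2e^{x^2/2}$ for all $m$. So $H_\alpha^2\leq\exp(W+Cs\log\Lambda)$. By the Cauchy--Schwarz inequality, and since $1/(1+\kappa)<1-\kappa/2$,
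\[
4\psi_0^2\leq4\sum_{\alpha\in\mathcal A}H_\alpha^2\leq\exp(W+Cs\log\Lambda)\leq\exp(W+\Lambda^{1-\kappa/2})
\]
when $\Lambda$ is large.

Finally, on the set where $|\psi|>2|\psi_0|$ we have $|\psi|\leq2|\psi-\psi_0|$. So the integral of $\psi^2$ over this set is at most $1/4$. This proves the proposition. \qed

\appendix
\section{Three lemmas on the Brownian bridge}

\begin{lemma}\label{lem:V}
There is a universal constant $C_0$ such that
\[
V(B):=0\vee\sup_\cP\sum_{I\in\cP}\left(\frac{(\osc_IB)^2}{|I|}-\frac{C_0}6\right)
\]
satisfies $\E e^{cV(B)}\leq C$ for a Brownian bridge $B$.
\end{lemma}

\begin{proof}
Write $B(x)=\mathsf B(x)-x\mathsf B(1)$ with $\mathsf B$ a Brownian motion. Then
\[
\sum_{I\in\cP}\frac{(\osc_IB)^2}{|I|}\leq2\mathsf B(1)^2+2\sum_{I\in\cP}\frac{(\osc_I\mathsf B)^2}{|I|}.
\]
The terms of the last sum are independent copies of $(\osc_{[0,1]}\mathsf B)^2$. So for a small universal $c$, the Cauchy--Schwarz inequality gives
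\[
\E\exp\Big(c\sum_{I\in\cP}\frac{(\osc_IB)^2}{|I|}\Big)\leq2^{|\cP|+1}.
\]
There are at most $4^m$ dyadic partitions with $m$ intervals. Choose $C_0$ with $e^{-cC_0/6}\leq1/16$, and sum over $\cP$.
\end{proof}

\begin{lemma}\label{lem:ball}
Every profile $f$ satisfies $\nu(\{f':\sup|f'-f|\leq5\})\geq ce^{-CW(f)}$.
\end{lemma}

\begin{proof}
Starting from $[0,1]$, bisect each dyadic interval on which $f$ oscillates by more than $4$. This stops after finitely many steps. Let $\bar f$ be the linear interpolation of $f$ on the resulting partition. Then $\sup|f-\bar f|\leq4$.

Let $\mathcal J$ be the family of minimal bisected intervals, which do not overlap. Every bisected interval contains one of them. Summing a geometric series over the intervals that contain a given $J\in\mathcal J$, we get
\[
\int(\bar f')^2\leq C\sum_{J\text{ bisected}}|J|^{-1}\leq C\sum_{J\in\mathcal J}|J|^{-1}.
\]
By \eqref{eq:family},
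\[
9\sum_{J\in\mathcal J}|J|^{-1}\leq W(f)+C_0\Big(1+\sum_{J\in\mathcal J}k_J\Big).
\]
We have $C_0k_J\leq|J|^{-1}$ for all but a bounded number of dyadic intervals. So $\int(\bar f')^2\leq C(1+W(f))$. The Cameron--Martin formula and Jensen's inequality give
\[
\nu(\{f':\sup|f'-\bar f|\leq1\})\geq e^{-\frac12\int(\bar f')^2}\,\nu(\{f':\sup|f'|\leq1\}),
\]
and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:grids}
Let $\psi^{(m)}$ be the component of $\psi\in L^2(\nu)$ in the $m$-th Wiener chaos. Then
\[
\sum_{m\geq1}\big(1-(1-2n^{-2})^m\big)\|\psi^{(m)}\|_2^2\leq S_n(\psi).
\]
In particular $\Var_\nu(\psi)\leq n^2S_n(\psi)$.
\end{lemma}

\begin{proof}
Let $\Pi$ and $\Pi'$ be the conditional expectations given the increments of $f$ over the dyadic grid and over the shifted grid. Given these increments, the bridges on the arcs of a grid are independent. The Efron--Stein inequality therefore gives
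\[
\|\psi-\Pi\psi\|_2^2+\|\psi-\Pi'\psi\|_2^2\leq S_n(\psi).
\]
Identify the first chaos with the mean-zero functions in $L^2(\R/\Z)$. There $\Pi$ and $\Pi'$ average over the arcs of the two grids. If a step function on the first grid has values $(v_i)$, then its image under $\Pi'$ has values $(v_i+v_{i+1})/2$. By the discrete Fourier transform, $\Pi'\Pi$ has norm $\cos(\pi/n)\leq1-2n^{-2}$ on the first chaos.

On the $m$-th chaos both projections act by their $m$-th tensor powers. So $\Pi'\Pi$ has norm at most $(1-2n^{-2})^m$ there. Any two orthogonal projections satisfy $\|\Pi+\Pi'\|\leq1+\|\Pi'\Pi\|$. Hence $2-\Pi-\Pi'\geq1-(1-2n^{-2})^m$ on the $m$-th chaos, which is the claim.
\end{proof}

\end{document}
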